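\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mc}{\mathcal}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\pr}[1]{\langle #1\rangle}
\DeclareMathOperator*{\Av}{\mathbb{E}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\ord}{ord}

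\begin{document}
\title{Nonvanishing of $2$-adic heights and the symmetric cube Bloch--Kato conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be a non-CM newform of even weight and trivial character. When the symmetric cube $L$-function of $F$ has sign $-1$, Mundy has constructed, under further hypotheses, a nonzero class in the corresponding Bloch--Kato Selmer group. We take $p=2$ and prove unconditionally that, for $100\%$ of the quadratic twists of $F$, any nonzero class has nonzero cyclotomic $2$-adic height, has nonzero localization at $2$, and spans the Selmer group. In odd level it follows that the dimension of the Selmer group equals the order of vanishing of the algebraic $2$-adic $L$-function. The same holds for every odd symmetric power. We also obtain Schneider's conjecture at $p=2$ for $100\%$ of the quadratic twists of any elliptic curve over $\Q$.

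The first order cyclotomic deformation of a symplectic representation is orthogonal. We exploit this with a version of Smith's method for orthogonal lattices that need not be semisimple.
\end{abstract}

\tableofcontents

\section*{Introduction}
Let $F$ be a newform of even weight $k\geq 2$, level $N$ and trivial character, without complex multiplication. For a prime $p$, let $\rho_F$ be its $p$-adic Galois representation, with determinant $\chi_{\rm cyc}^{k-1}$, and put
\[V=\Sym^3(\rho_F)(\tfrac{4-3k}{2}).\]
Bloch and Kato \cite{BK} predict that $\dim H^1_f(\Q,V)$ is the order of vanishing of the symmetric cube $L$-function at its center. In the $p$-adic form of this conjecture \cite{PR}, the complex $L$-function is replaced by a $p$-adic one, and the prediction then includes the nondegeneracy of the cyclotomic height pairing on $H^1_f(\Q,V)$.

Mundy \cite{Mun} proves that $H^1_f(\Q,V)\neq0$ when the order of vanishing is odd. He assumes that $k\geq4$, that none of $p,4,9$ divides $N$, that the Hecke polynomial at $p$ has distinct roots, and that two consequences of Arthur's conjectures for $G_2$ hold. To turn this into an equality, one has to know that his class spans the Selmer group and that its height is not zero. We prove this for $p=2$ and almost all quadratic twists of $F$.

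For a squarefree integer $d$, write $V^d$ for the twist of $V$ by the character $\chi_d$ of $\Q(\sqrt d)$. This is the representation attached as above to $F\otimes\chi_d$. Locally at $2$, the character $\chi_d$ is one of eight characters $\chi$. For each of them, fix a proper subspace $L_\chi\subsetneq H^1_f(\Q_2,V\otimes\chi)$, and fix a local splitting with which to define heights. Any splitting is allowed; see Section \ref{ssheights}.

\begin{introthm}\label{thmA}
Let $p=2$. For all squarefree $d$ outside a set of density zero, every nonzero class $c\in H^1_f(\Q,V^d)$ has the following properties.
\begin{enumerate}[label=(\alph*)]
\item It spans $H^1_f(\Q,V^d)$.
\item Its localization at $2$ does not lie in $L_{\chi_d}$. In particular it is not zero.
\item Its cyclotomic $2$-adic height $h(c,c)$ is not zero.
\end{enumerate}
\end{introthm}

The theorem is unconditional. It assumes nothing about the level, the reduction at $2$, or the residual representation.

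When $N$ is odd, a noncritical refinement of $F$ at $2$ defines a Selmer complex for $V^d$ over the cyclotomic $\Z_2$-extension \cite{Pot}. Its characteristic series $\mc L_d(T)$ is the algebraic $2$-adic $L$-function, and $T=0$ is the center.

\begin{introthm}\label{thmB}
Let $p=2$ and let $N$ be odd. For all squarefree $d$ outside a set of density zero,
\[\ord_{T=0}\mc L_d(T)=\dim H^1_f(\Q,V^d)\leq1.\]
\end{introthm}

Together with the main theorem of \cite{Mun}, these give the following sharper form of that theorem.

\begin{introthm}\label{thmC}
Assume the two conjectures used in \cite{Mun}. For all $d$ outside a set of density zero, if $F\otimes\chi_d$ satisfies Mundy's hypotheses with $p=2$, then $H^1_f(\Q,V^d)$ has dimension exactly one, and his class has nonzero localization at $2$ and nonzero height. If $N$ is odd, then moreover $\mc L_d$ has a simple zero at the center.
\end{introthm}

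For example, if $F=\Delta$, then his hypotheses hold for every $d\equiv1\pmod 4$ that is prime to $3$.

We prove Theorem \ref{thmA} for a general class of symplectic representations (Theorem \ref{thmmain}). This class contains every odd symmetric power of $\rho_F$, and the Tate module of every elliptic curve over $\Q$. So on $100\%$ of the quadratic twists of an elliptic curve, all points of infinite order have nonzero $2$-adic height, as Schneider's conjecture \cite{Sch} predicts.

Our results have three limits. We prove nothing for odd $p$. We do not determine the order of vanishing of the complex $L$-function. Finally, the existence of the class in Theorem \ref{thmC} is taken from \cite{Mun}, together with its hypotheses.

Nonvanishing of $p$-adic heights is known in few cases. Bertrand \cite{Ber} treated CM elliptic curves by transcendence methods, and Burungale and Disegni \cite{BD} treated families of CM abelian varieties. Burungale and Skinner \cite{BS} handled a positive proportion of the twists of certain elliptic curves for which $3$ is an Eisenstein prime. Statements like (a) originate in work of Smith \cite{Sm1,Sm2,Sm3}, who proved them for all elliptic curves over $\Q$, and for other Galois modules under technical conditions. For us (a) is a step towards (b) and (c), which are the point of the paper.

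Here is the idea. If the Selmer group is a line on which the height vanishes, then its generator lifts to the first order cyclotomic deformation of $V^d$; compare \cite{Nek2}. That deformation is a nonsplit extension of $V^d$ by itself, and it carries a \emph{symmetric} pairing with values in $\chi_{\rm cyc}$. Failures of (a) and (b) give classes in $V^d\oplus V^d$, which has such a pairing too. So all three assertions follow from a single statement, Theorem \ref{thmlattice}: twists of an orthogonal lattice rarely have a Selmer cocycle whose values fill the lattice. We have no control over the lattice that a class generates, so this must be proved without any condition modulo $2$.

We now describe the sections. Section \ref{seclat} states the theorem on lattices and bounds the number of relevant cocycles modulo $2$. The analytic input is the Chebotarev theorem in families of Lemke Oliver and Smith \cite{LOS}.

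Section \ref{secrefl} defines an obstruction of Cassels--Tate type to lifting a cocycle modulo $2^m$, and expresses its alternating sum over an $m$-dimensional cube of twists by Frobenius elements. The use of grids and cubes of twists, and of laws of this kind, is due to Smith \cite{Sm1}; for a single edge see \cite{Sm0,Mor,MS}. For a symmetric pairing the obstruction has to be followed modulo $4$ rather than modulo $2$. We do this with an explicit quadratic refinement, in the spirit of the theta groups used in \cite{PoR,MS}.

Section \ref{secequi} deduces that the obstruction is nonzero at least half of the time, using the box norms of Gowers \cite{Gow}, and completes the proof of the theorem on lattices. Section \ref{secheights} applies it to heights.

Other upper bounds for symmetric cube Selmer groups have been obtained from Euler systems, under nonvanishing hypotheses, by Wang \cite{Wan} and by Loeffler and Zerbes \cite{LZ}. Parity results in Hida families appear in \cite{GJS}.

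\section*{Notation and conventions}
\subsubsection*{Galois groups and twists}
We write $G=G_\Q$, and $G_S$ for its maximal quotient unramified outside $S$. For each place $v$ we choose a decomposition group $G_v\subset G$. For an odd prime $q$ we also choose a Frobenius element $\sigma_q\in G_q$ and an element $\tau_q$ of the inertia group that generates tame inertia. We call $(G_q,\sigma_q,\tau_q)$ the \emph{marking} at $q$, and we will sometimes replace it by a conjugate.

We write $\chi_d=(-1)^{\epsilon_d}$ with $\epsilon_d$ valued in $\{0,1\}$, and $A^d=A\otimes\chi_d$ for a $G$-module $A$. Densities are taken among squarefree integers ordered by absolute value. The symbol $\Av$ denotes an average over a finite set.

\subsubsection*{Cohomology}
Cochains are continuous and inhomogeneous, with coboundary $\partial$. For a pairing $b$ we write $b(x\cup y)$ for the associated cup product. Local invariants of classes with coefficients in $\Z/4(1)$ are viewed in $\Z/4$. We use local and global duality as in \cite[Chapters VII, VIII]{NSW}. In particular, if $S$ is finite and contains $2$ and $\infty$, then a class in $H^2(G_S,\mu_{2^j})$ is determined by its local invariants, these sum to zero, and $H^3(G_S,\mu_{2^j})\cong H^3(\mathbb R,\mu_{2^j})$.

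\section{Orthogonal lattices and their twists}\label{seclat}
Section \ref{sssel} states the theorem that occupies the first three sections. Section \ref{sscheb} arranges the twists in boxes on which the Chebotarev theorem is available, and Section \ref{ssmod2} counts cocycles modulo $2$ in such a box.

\subsection{Selmer cocycles}\label{sssel}
\begin{definition}
An \emph{orthogonal lattice} consists of:
\begin{itemize}
\item a free $\Z_2$-module $\Lambda$ of finite rank $r$ with a continuous action of $G$, unramified outside a finite set $\Sigma\supset\{2,\infty\}$;
\item a symmetric equivariant pairing $b:\Lambda\times\Lambda\to\Z_2(1)$ that is not zero modulo $2$;
\item for each $v\in\Sigma$ and each character $\chi:G_v\to\{\pm1\}$, a subspace $\mc H_{v,\chi}$ of $H^1(G_v,\Lambda[\tfrac12]\otimes\chi)$ that is isotropic for the cup product defined by $b$.
\end{itemize}
\end{definition}

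Fix an orthogonal lattice until the end of Section \ref{secequi}. Put $M=\Lambda/2\Lambda$, and let $K$ be the field cut out by $\Lambda/8\Lambda$. Since $b$ takes a unit value, $K$ contains $\mu_8$. Let $\Sigma_d$ be the union of $\Sigma$ and the set of primes dividing $d$.

For $v\in\Sigma$, call a cocycle $G_v\to\Lambda^d$ \emph{admissible} if its rational class lies in $\mc H_{v,\chi_d}$. If $q\in\Sigma_d\setminus\Sigma$, then $\tau_q$ acts on $\Lambda^d$ by $-1$. So every cocycle $G_q\to\Lambda^d$ has the form
\begin{equation}\label{eqlocal}
g\mapsto(g-1)w,\qquad w\in\tfrac12\Lambda,
\end{equation}
and we call all of these admissible. As $H^2(G_v,\Z_2(1))$ is torsion free, the cup product of two admissible cocycles vanishes in it.

\begin{definition}
An \emph{$m$-Selmer cocycle} for $d$ is a cocycle $c:G_{\Sigma_d}\to\Lambda^d/2^m$ whose restriction to each $G_v$, $v\in\Sigma_d$, is the reduction of an admissible cocycle. It is \emph{full} if its reduction modulo $2$ maps $G_{K(\sqrt d)}$ onto $M$.
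\end{definition}

These notions do not depend on the markings outside $\Sigma$.

\begin{theorem}\label{thmlattice}
The upper density of the set of $d$ that have a full $m$-Selmer cocycle tends to $0$ as $m\to\infty$.
\end{theorem}

\subsection{Background on the Chebotarev theorem in families}\label{sscheb}
Fix an integer $D\geq2|M|[K:\Q]$. The following is contained in \cite[\S1.2]{LOS}.

\begin{theorem}[Lemke Oliver--Smith]\label{thmLOS}
Let $0<\varepsilon<1$. There is a constant $c>0$ and a set of \emph{bad} fields, among the nontrivial Galois extensions of $\Q$ of degree at most $D$, with the following properties. The number of bad fields of absolute discriminant at most $\Delta$ is $O(\Delta^{2\varepsilon})$. If $K'$ is not bad and $\xi$ is a faithful irreducible character of $\Gal(K'/\Q)$, then, summing over unramified primes,
\[\Big|\sum_{q\leq H}\xi(\sigma_q)\Big|\leq H\exp(-c\sqrt{\log H})\qquad\text{for }H\geq(\log\Delta_{K'})^{2+D/(2\varepsilon)}.\]
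\end{theorem}

Let $X\to\infty$, and put $\LL=\log\log X$ and $Y=\exp(\LL^{10})$. A quantity is \emph{negligible} if it is $O(\exp(-c\LL^5))$ for a constant $c>0$. This property survives raising to a fixed positive power and multiplication by $\exp(O(\LL^3))$.

A prime is \emph{large} if it exceeds $Y$. Cut the half line $(Y,\infty)$ at the points $Y(1+1/\log X)^j$. By an \emph{interval} we mean the set of primes in one of the pieces that meet $(Y,X]$. By the prime number theorem, an interval containing $q$ has at least $q^{9/10}$ elements. A \emph{box} is a set
\[\mc B=\{d_sq_1\cdots q_n : q_i\in I_i\},\]
where $d_s$ is squarefree with no large prime factor and $I_1,\dots,I_n$ are distinct intervals. Distinct boxes are disjoint.

A Galois field $K'$ is \emph{equidistributed} if, for every interval $I$ and every $g\in\Gal(K'/\Q)$, the proportion of $q\in I$ with $\sigma_q|_{K'}=g$ differs from $[K':\Q]^{-1}$ by a negligible amount, with constants depending only on $D$ and $\Sigma$. This is unaffected if all the markings in one interval are conjugated by the same element. An integer $u$ is \emph{good} if every Galois field of degree at most $D$ that is unramified outside $\Sigma$ and $u$ is equidistributed.

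\begin{lemma}\label{lembox}
The markings at large primes can be chosen so that all but $o(X)$ of the squarefree $d$ with $|d|\leq X$ lie in a box $\mc B\subset[-2X,2X]$ with the following properties.
\begin{enumerate}[label=(\arabic*)]
\item We have $\LL/2\leq n\leq2\LL$, and $d_s$ has at most $20\log\LL$ prime factors.
\item If four primes are drawn independently from each $I_i$, then the product of $d_s$ and all of these primes is good, except with negligible probability.
\end{enumerate}
\end{lemma}

\begin{proof}
The number of $d$ with two prime factors in one interval is $O(X\LL/\log X)$. Property (1) holds for almost all $d$ by the Tur\'an--Kubilius inequality, and it implies $\mc B\subset[-2X,2X]$.

For a field $K'$ of degree at most $D$, let $\mathfrak r(K')$ be the product of its ramified primes outside $\Sigma$. Then $\Delta_{K'}\ll\mathfrak r(K')^D$. Take $\varepsilon=1/(8D)$ in Theorem \ref{thmLOS}, and let $\mc R$ be the set of values $\mathfrak r(K')>\log\LL$ with $K'$ bad. It has $O(H^{1/4})$ elements below $H$. Write $\mathfrak r=\mathfrak r_s\mathfrak r_l$, where $\mathfrak r_l$ collects the large primes.

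The number of $d$ divisible by an element of $\mc R$ is $o(X)$. Also
\[\sum_{0<|d|\leq X}\ \sum_{\mathfrak r\in\mc R,\ \mathfrak r_l>1,\ \mathfrak r_s\mid d}\mathfrak r_l^{-1/2}\leq2X\sum_{\mathfrak r\in\mc R,\ \mathfrak r>Y}\mathfrak r^{-1/2}\ll XY^{-1/4}.\]
After discarding $o(X)$ integers, we may thus assume that no element of $\mc R$ divides $d_s$ and that the inner sum on the left is at most $Y^{-1/8}$. This inner sum bounds the probability that an element of $\mc R$ divides the product $u$ in (2).

Suppose that none does, and let $K'$ be Galois of degree at most $D$ and unramified outside $\Sigma$ and $u$. Then $\Delta_{K'}\leq X^{O(1)}$. A nontrivial irreducible character of $\Gal(K'/\Q)$ is a faithful character for some subfield. If that subfield is not bad, Theorem \ref{thmLOS} applies for all $H\geq Y$. If it is bad, its discriminant is $(\log\LL)^{O(1)}$. In that case the effective Chebotarev theorem \cite{LO}, with Stark's bound for an exceptional zero \cite{Sta}, gives an estimate of the same form for $H\geq Y$. So the conjugacy class of $\sigma_q$ is equidistributed in each interval, with negligible error.

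Finally, conjugate the markings by independent Haar random elements of $G$. For given $K'$, $I$ and $g$, Hoeffding's inequality shows that the proportion of $q\in I$ with $\sigma_q|_{K'}=g$ is within $Y^{-1/4}$ of its mean, except with probability at most $2\exp(-Y^{2/5})$. There are only $X^{O(1)}$ triples $(K',I,g)$, so some choice works for all of them.
\end{proof}

From now on $\mc B$ is a box as in the lemma. All estimates will be uniform in $\mc B$.

\subsection{Selmer cocycles modulo $2$}\label{ssmod2}
Let $\bar c$ be a $1$-Selmer cocycle for $d\in\mc B$. For $q\in\Sigma_d\setminus\Sigma$, put $t_q=\bar c(\tau_q)$. By \eqref{eqlocal}, we have $t_q\in M^{G_q}$, and the class of $\bar c$ on $G_q$ is a function $\delta_{q,d}(t_q)$ of $t_q$. If $q$ splits completely in $K$, then
\begin{equation}\label{eqsplit}
\bar c(g)=\epsilon_d(g)t_q\qquad(g\in G_q).
\end{equation}
We say that $\bar c$, or the tuple $(t_q)$, is \emph{spread} if $M$ is spanned by the elements $gt_q-t_{q'}$, where $g\in G$ and $q,q'$ are large primes dividing $d$. A large prime $q\mid d$ is \emph{idle} for $\bar c$ if it splits completely in $K$ and $t_q=0$. By \eqref{eqsplit}, this says that $q$ splits completely in the extension $K(\bar c)$ of $K$ cut out by $\bar c|_{G_K}$.

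Let $\mc S$ be the set of pairs $(d,\bar c)$, where $d\in\mc B$ and $\bar c$ is a spread $1$-Selmer cocycle for $d$.

\begin{proposition}\label{propmoment}
\begin{enumerate}[label=(\alph*)]
\item For large $X$ we have $|\mc S|\leq C|\mc B|$, with $C$ depending only on the orthogonal lattice.
\item For fixed $m$, only $o(|\mc B|)$ pairs in $\mc S$ have at most $m$ idle primes.
\item For all but $o(|\mc B|)$ of the $d\in\mc B$, every full $1$-Selmer cocycle is spread.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $d\in\mc B$ at random, and condition on the elements $\sigma_{q_i}|_K$. The conditioning event has probability at least $\exp(-O(\LL))$, and it fixes the space $\Pi=\prod_qM^{G_q}$ of possible tuples. Each tuple comes from $O(1)$ cocycles, because two of these differ by a cocycle on $G_\Sigma$. We claim that a given spread tuple occurs with probability $O(1/|\Pi|)$.

Choose a set $J\subset\{1,\dots,n\}$ of at most $2r$ indices that already witness that the tuple is spread. Fix the primes $q_i$ with $i\notin J$, and let $d_0$ be their product with $d_s$. At a negligible cost we may assume that $d_0$ is good. Let $M^*=\Hom(M,\mu_2)$, and let $\mc T\subset H^1(G_{\Sigma_{d_0}},M^*)$ be the group of classes that are trivial at all $v\in\Sigma$. The Greenberg--Wiles formula gives $|\mc T|\gg|\Pi|$.

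If the tuple occurs, then by reciprocity the local pairings of $\beta$ with the classes $\delta_{q,d}(t_q)$ sum to zero for every $\beta\in\mc T$. At $q_i$ with $i\in J$, the pairing is $\pr{t_i,\beta(\sigma_{q_i})}$. At $q\mid d_0$, formula \eqref{eqlocal} gives $\delta_{q,d}(t_q)=\delta_{q,d_0}(t_q)+\epsilon_{d/d_0}t_q$, and the second term pairs with $\beta$ to give
\[\pr{t_q,\beta(\tau_q)}\sum_{i\in J}\epsilon_{q_i}(\sigma_q).\]
Let $u$ be the product of the $q\in\Sigma_{d_0}\setminus\Sigma$ with $\pr{t_q,\beta(\tau_q)}\neq0$. The classes $q_i\bmod4$ have been fixed. So by quadratic reciprocity the condition for $\beta$ reads
\[\sum_{i\in J}\xi_i(\sigma_{q_i})=\text{constant},\qquad\xi_i(g)=\pr{t_i,\beta(g)}+\epsilon_u(g).\]
We have $\xi_i(hg)=\xi_i(h)+\xi_i(g)$ for $h\in G_K$. If some $\xi_i$ is nonzero on $G_K$, then $(-1)^{\sum\xi_i(\sigma_{q_i})}$ has negligible mean, since $d_0$ is good. If every $\xi_i$ vanishes on $G_K$, then conjugation gives $\pr{gt_i,\beta(h)}=\epsilon_u(h)$ for all $g\in G$, $h\in G_K$ and $i\in J$. Then $\beta(h)$ kills all the $gt_i-t_j$, so $\beta$ vanishes on $G_K$. There are $O(1)$ such classes. Averaging over $\beta\in\mc T$, we see that all the conditions hold with probability $O(1/|\mc T|)$, plus a negligible error. As $|\Pi|=\exp(O(\LL))$, the claim follows.

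Summing over tuples gives (a). With probability $1-o(1)$, at least $n/(2[K:\Q])$ of the $q_i$ split completely in $K$. In that case the proportion of tuples with at most $m$ zeros at these indices is $o(1)$. This gives (b).

For (c), let $\bar c$ be full but not spread, and let $M'\neq M$ be the span of the $gt_q-t_{q'}$. This is a submodule, and the $t_q$ at large primes all have the same $G$-invariant image $t\in M/M'$. The cocycle $c'=\bar c-\epsilon_dt$, with values in $M/M'$, is unramified outside $\Sigma_{d_s}$. It is nonzero on $G_K$ because $\bar c$ is full. By \eqref{eqsplit}, it vanishes at $\sigma_{q_i}$ whenever $q_i$ splits completely in $K$. There are $\LL^{O(1)}$ candidates for $(M',c')$. Since $d_s$ is good, each $q_i$ independently rules out a given candidate with probability at least $1/(3[K:\Q])$. As $n\geq\LL/2$, we obtain (c).
\end{proof}

\begin{lemma}\label{lemtight}
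Suppose that $d$ has exactly $u\geq1$ full $1$-Selmer cocycles. Then each of them is the reduction of at most $(2^ru)^2$ cocycles that are $3$-Selmer.
\end{lemma}

\begin{proof}
Choose $h_1,\dots,h_r\in G_{K(\sqrt d)}$ at which some full cocycle takes the values of a basis of $M$. Then $\bar c\mapsto\det(\bar c(h_j))$ is a nonzero polynomial function of degree at most $r$ on the $\F_2$-vector space of $1$-Selmer cocycles. Such a function is nonzero on a proportion at least $2^{-r}$ of the space, so the space has at most $2^ru$ elements. Now two $j$-Selmer cocycles that agree modulo $2^{j-1}$ differ by $2^{j-1}$ times a $1$-Selmer cocycle, because admissibility is a condition on the rational class. Apply this with $j=2,3$.
\end{proof}

\section{The reflection law}\label{secrefl}
Fix $m\geq4$. In Section \ref{sscells} we let $m$ idle primes vary and describe the cocycles modulo $2^m$ in the resulting family. Section \ref{ssobs} defines an obstruction to lifting them further. Section \ref{ssext} constructs a central extension, and Section \ref{sscube} uses it to sum the obstruction over a cube.

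\subsection{Cells and colours}\label{sscells}
Let $(d,\bar c)\in\mc S$ have more than $m$ idle primes. Let $p_1,\dots,p_m$ be the smallest ones, and put $d_0=d/(p_1\cdots p_m)$ and $\Sigma_0=\Sigma_{d_0}$. Let $P_i$ be the set of primes $q$ in the interval of $p_i$ that split completely in $K(\bar c)$ and satisfy $\chi_q=\chi_{p_i}$ on $G_v$ for every $v\in\Sigma_0$. All of them are $1$ modulo $8$. For $x\in P=P_1\times\dots\times P_m$, write $d(x)=d_0x_1\cdots x_m$, and abbreviate $\chi_{d(x)}$ and $\Lambda^{d(x)}$ to $\chi_x$ and $\Lambda^x$.

The pairs $(d(x),\bar c)$ lie in $\mc S$. They form the \emph{cell} of $(d,\bar c)$, and the cells partition the pairs with more than $m$ idle primes. An idle prime still divides $d_0$, so the large primes dividing $d_0$ already witness that $\bar c$ is spread. Evaluating $\bar c$ at the elements $g\tau_qg^{-1}\tau_{q'}$ gives
\begin{equation}\label{eqonto}
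\bar c(G_{K(\sqrt{d_0})})=M.
\end{equation}

Fix a cell, and let $S=\Sigma_0\cup P_1\cup\dots\cup P_m$. Let $\Gamma$ and $\Gamma_0$ be the Galois groups over $\Q$ of the maximal pro-$2$ extensions of $K$ unramified outside $S$ and $\Sigma_0$. Then $\Gamma$ is topologically generated by any lifts of generators of $\Gamma_0$, together with the $\tau_q$ for $q\in S\setminus\Sigma_0$. Indeed, this may be checked modulo the Frattini subgroup of the image of $G_K$, where conjugation of $\tau_q$ factors through $\Gal(K/\Q)$. For the same reason $\Gamma_0$ has $O(\LL)$ generators.

Choose a list $(g_j)$ of $O(\LL)$ elements of $G$, consisting of topological generators of each $G_v$ with $v\in\Sigma_0$, and of lifts of generators of $\Gamma_0$ that fix $\sqrt q$ for all $q\in S\setminus\Sigma_0$. The signs $\chi_x(g_j)$ do not depend on $x$.

\begin{definition}
A \emph{colour} is a tuple $\ba=((a_j)_j,v_1,\dots,v_m)$ of elements of $\Lambda/2^m$. It is \emph{realized} at $x\in P$ if there is a cocycle $c_x:\Gamma\to\Lambda^x/2^m$, necessarily unique, with
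\[c_x(g_j)=a_j,\qquad c_x(\tau_q)=(\chi_x(\tau_q)-1)v_i\quad(q\in P_i).\]
It is \emph{admissible} if $a_j\equiv\bar c(g_j)\pmod2$ for all $j$, and if for each $v\in\Sigma_0$ there is an admissible cocycle $c_v:G_v\to\Lambda^x$ whose reduction takes the values $a_j$ on the chosen generators of $G_v$. This does not depend on $x$.
\end{definition}

Let $R$ be the ring of functions $P\to\Z_2$ spanned by the functions $2^{|T|}f$, where $T\subset\{1,\dots,m\}$ and $f$ depends only on the coordinates in $T$. For each $g\in G$, it contains $x\mapsto\chi_x(g)$. Call a subset of $P$ \emph{algebraic} if it is the common zero set modulo $2^m$ of some elements of $R$.

\begin{lemma}\label{lemglue}
The set $Z(\ba)$ of points at which $\ba$ is realized is algebraic. For each $g\in\Gamma$, the function $x\mapsto c_x(g)$ on $Z(\ba)$ is the reduction of an element of $R\otimes\Lambda$.
\end{lemma}

\begin{proof}
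Let $\Phi$ be the free group on the $g_j$ and the $\tau_q$. It acts on $R\otimes\Lambda$, at the point $x$ through $\Lambda^x$. Lift $\ba$ to $\Lambda$, and let $\hat c:\Phi\to R\otimes\Lambda$ be the cocycle with $\hat c(g_j)=a_j$ and $\hat c(\tau_q)=(\tau_q-1)v_i$. There is a finite quotient $\Gamma'$ of $\Gamma$ through which the actions on all the $\Lambda^x/2^m$, and all cocycles with values in them, factor. The colour is realized at $x$ exactly when $\hat c(w)(x)\equiv0\pmod{2^m}$ for every $w$ in the kernel of the surjection $\Phi\to\Gamma'$. In that case $c_x$ is induced by $\hat c(\cdot)(x)$.
\end{proof}

For the rest of this section, fix an admissible colour $\ba$ and the local cocycles $c_v$, $v\in\Sigma_0$. Each $c_x$ reduces to $\bar c$, since the two agree on generators.

\begin{lemma}\label{lemgauge}
There are $h_1,\dots,h_m\in G$ such that $c_x(h_i\tau_qh_i^{-1})=0$ for all $q\in P_i$ and all $x\in Z(\ba)$.
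\end{lemma}

\begin{proof}
Let $\Gamma$ act on $\Lambda^x/2^m$ by the affine maps $w\mapsto gw+c_x(g)$. Then $\tau_q$ fixes $-v_i$ for $q\in P_i$. Let $H$ be the subgroup generated by the chosen lifts of generators of $\Gamma_0$. Its affine action does not depend on $x$. By \eqref{eqonto}, for each $t\in M$ there is an $h\in H$ acting trivially on $\Lambda^x/8$ with $\bar c(h)=t$. For $j<m$, the element $h^{2^j}$ acts on $\Lambda/2^{j+1}$ as translation by $2^jt$. So $H$ acts transitively on $\Lambda/2^m$, and we choose $h_i\in H$ taking $-v_i$ to $0$.
\end{proof}

While working with $\ba$, we conjugate all the markings in the interval of $P_i$ by $h_i$. Then $c_x$ vanishes on the inertia subgroup of $G_q$ for every $q\in S\setminus\Sigma_0$. If $q=x_i$, it follows that $c_x$ takes inertia invariant values on $G_q$, so that
\begin{equation}\label{eqsmall}
c_x(G_{x_i})\subset2^{m-1}\Lambda/2^m\Lambda.
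\end{equation}
In particular, $c_x\bmod2^{m-1}$ is an $(m-1)$-Selmer cocycle.

\subsection{The obstruction}\label{ssobs}
Let $x\in Z(\ba)$. Fix a cochain $\tilde c_x:G_S\to\Lambda^x$ lifting $c_x$. We also fix local lifts $c_{x,v}$ for $v\in S$. If $v\in\Sigma_0$, let $c_{x,v}=c_v$. If $v=q\notin\Sigma_0$, lift $c_x(\sigma_q)$ to $\Lambda$, extend this to a cocycle on the closure $\widehat\Z$ of $\sigma_q^{\Z}$, and extend again to a function on $G_q$ that is constant on cosets of inertia. Then $c_{x,q}$ is an unramified cocycle if $q\nmid d(x)$, and it has values in $2^{m-1}\Lambda$ otherwise. Put
\[y_x=2^{-m}\partial\tilde c_x,\qquad w_{x,v}=2^{-m}(\tilde c_x-c_{x,v}).\]
The cochain $b(\tilde c_x\cup y_x)$ is a $3$-cocycle modulo $4$. On $G_v$ it equals $-\partial b(\tilde c_x\cup w_{x,v})$ modulo $4$, because either $c_{x,v}$ is a cocycle or $\tilde c_x\equiv0\pmod4$ there. Being trivial at $\infty$, it equals $\partial\zeta_x$ for some $2$-cochain $\zeta_x$ on $G_S$ with values in $\Z/4(1)$. Define
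\[\lambda(x)=\sum_{v\in S}\inv_v\big(\zeta_x+b(\tilde c_x\cup w_{x,v})\big)\in\Z/4.\]
By reciprocity this does not depend on $\zeta_x$.

\begin{lemma}\label{lemvanish}
If $c_x\bmod8$ is the reduction of an $(m+2)$-Selmer cocycle $c'$, then $\lambda(x)=0$.
\end{lemma}

\begin{proof}
Enlarge the coefficients to $(2^{-m}\Z/4\Z)(1)$. The coboundary of $-2^{-m}b(c'\cup\tilde c_x)$ is $b(c'\cup y_x)=b(\tilde c_x\cup y_x)$, so this cochain may be used in place of $\zeta_x$. This gives
\[\lambda(x)=-\sum_{v\in S}\inv_v\big(2^{-m}b(c'\cup c_{x,v})\big).\]
The terms with $v\in\Sigma_0$ vanish by isotropy. At $v=x_i$ we have $c'\equiv0\pmod8$ by \eqref{eqsmall}, and $c_{x,v}\equiv0\pmod{2^{m-1}}$, so the cochain is zero. At the remaining places it is unramified.
\end{proof}

\subsection{A central extension}\label{ssext}
Choose distinct primes $p_i^0,p_i^1\in P_i$ for each $i$. They span a \emph{cube}, with vertices $x_\omega=(p_i^{\omega_i})_i$ for $\omega\in\{0,1\}^m$. Write $|\omega|=\sum\omega_i$, and put
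\[\ell_0=p_m^0,\qquad\ell=p_m^1,\qquad\psi=\epsilon_{p_1^0p_1^1},\qquad\epsilon=\epsilon_{\ell_0\ell}.\]
Let $s_i(\omega)=(-1)^{\omega_i}$ and $s_T=\prod_{i\in T}s_i$. Let $W$ be the module of functions on the face $\omega_m=0$ of the form
\[w=\sum_{T\subset\{1,\dots,m-1\}}s_Tw_T,\qquad w_T\in\Lambda.\]
The group $G$ acts on $W$, at the vertex $\omega$ through $\Lambda^{x_\omega}$. So $g$ acts as its action on $\Lambda$ times some $\pm s_T$, and $1\in T$ exactly when $\psi(g)=1$. The module $W$ contains the module $U$ of all functions on the face with values in $2^{m-1}\Lambda$.

With complements taken in $\{1,\dots,m-1\}$, define
\begin{equation}\label{eqB}
B(w,w')=\sum_{1\notin T}b(w_T,w'_{T^c})=2^{-m}\sum_{\omega,\omega'}(-1)^{|\omega'|}b(w(\omega),w'(\omega')),
\end{equation}
where $\omega,\omega'$ run over pairs of vertices of the face that agree outside the first coordinate. Put $Q(w)=B(w,w)$ and
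\[\pr{w,w'}=B(w,w')+B(w',w)=2^{1-m}\sum_\omega(-1)^{|\omega|}b(w(\omega),w'(\omega)).\]
We will use three properties.
\begin{enumerate}[label=(B\arabic*)]
\item $B(gw,gw')$ equals $gB(w,w')$ if $\psi(g)=0$, and $gB(w',w)$ if $\psi(g)=1$. Hence $Q$ and $\pr{\ ,\ }$ are equivariant.
\item $B(s_1w,w)$ is even. Indeed, in the first sum in \eqref{eqB}, the term for $T$ equals the term for its complement in $\{2,\dots,m-1\}$.
\item $B(U,U)\subset4\Z_2(1)$, by the second sum in \eqref{eqB} and since $m\geq4$.
\end{enumerate}

On the whole cube, an element of $R\otimes\Lambda$ has the form $a+s_me$ with $(a,e)\in W\times W$. Its restrictions to the faces of $\ell_0$ and $\ell$ are $c=a+e$ and $a-e$. An element $g$ sends $(a,e)$ to $(ga,ge)$ if $\epsilon(g)=0$, and to $(ge,ga)$ if $\epsilon(g)=1$. For $f=(a,e)$ and $f'=(a',e')$, put
\[[f,f']=\pr{a,e'}+\pr{e,a'}=2^{-m}\sum_{\omega\in\{0,1\}^m}(-1)^{|\omega|}b(f(\omega),f'(\omega)).\]
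The functions with values in $2^m\Lambda$ form the submodule $\mc N=\{(a,e):a\pm e\in2U\}$ of $U\times U$.

Let $\mc G$ be the set $W\times W\times\F_2\times G_S$. For two elements $\mathbf x=(a,e,\gamma,g)$ and $\mathbf x_1=(a_1,e_1,\gamma_1,g_1)$, write $(a',e')=g(a_1,e_1)$, $c=a+e$, $c_1=a_1+e_1$ and $c'=a'+e'=gc_1$. Define
\[\theta_c=B(c,c')+\psi(g)Q(c')\bmod2,\]
and define $\theta_a$ and $\theta_e$ in the same way from $a,a'$ and $e,e'$.

We compute their coboundaries on $(W\times W)\rtimes G_S$. Let a double prime denote the components of $gg_1(a_2,e_2)$. Then
\[\theta_e(\mathbf x\mathbf x_1,\mathbf x_2)+\theta_e(\mathbf x,\mathbf x_1\mathbf x_2)+\theta_e(\mathbf x,\mathbf x_1)=B(e',e'')+\psi(g)\pr{e',e''}+\psi(g_1)Q(e'').\]
By (B1), this is $\theta_e(\mathbf x_1,\mathbf x_2)$ if $\epsilon(g)=0$ and $\theta_a(\mathbf x_1,\mathbf x_2)$ otherwise. The same computation applies to $\theta_c$, with no interchange. So
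\begin{equation}\label{eqtheta}
\partial\theta_c=0,\qquad\partial\theta_e=\epsilon\cup(\theta_a+\theta_e).
\end{equation}
Hence $\mathbf x\mathbf x_1=(a+a',e+e',\gamma+\gamma_1+\theta_c,gg_1)$ is a group law on $\mc G$. The elements $(a,e,0,1)$ with $(a,e)\in\mc N$ form a normal subgroup, which we identify with $\mc N$.

\begin{lemma}\label{lemOmega}
The following function is a $2$-cocycle on $\mc G$ with values in $\Z/4(1)$:
\[\Omega(\mathbf x,\mathbf x_1)=\pr{e,c'}+\epsilon(g)Q(c')+2\theta_e+2\epsilon(g)\big(\gamma_1+B(c_1,e_1)\big).\]
\end{lemma}

\begin{proof}
Let $\Psi=\pr{e,c'}+\epsilon(g)Q(c')$. Let $\partial'=\partial-2\epsilon\cup(\cdot)$ be the coboundary for $\Z_2(1)\otimes\chi_{\ell_0\ell}$. Then $\partial'Q(c)=-\pr{c,c'}-2\epsilon(g)Q(c')$, so
\[-2\Psi=\pr{(a-e)\cup c}+\partial'Q(c).\]
The functions $a-e$ and $c$ are cocycles with values in $W\otimes\chi_{\ell_0\ell}$ and $W$. So $\partial'\Psi=0$, that is, $\partial\Psi=2\epsilon\cup\Psi$.

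Now work modulo $2$. We have $ge_1=e'+\epsilon(g)c'$, so (B1) gives
\[B(c_1,e_1)=B(c',e')+\epsilon(g)Q(c')+\psi(g)\pr{c',e'}.\]
Therefore
\[\partial B(c,e)=B(c,e')+B(c',e)+\epsilon(g)Q(c')+\psi(g)\pr{c',e'}.\]
Substituting $a=c+e$ gives $\theta_c+\theta_a+\theta_e=B(c,e')+B(e,c')+\psi(g)\pr{c',e'}$. So $\partial B(c,e)=\Psi+\theta_c+\theta_a+\theta_e$. Since $\partial\gamma=\theta_c$, formula \eqref{eqtheta} yields
\[\partial\Omega=2\epsilon\cup\big(\Psi+\theta_a+\theta_e+\theta_c+\partial B(c,e)\big)=0.\qedhere\]
\end{proof}

Let $\mc E=\Z/4(1)\times\mc G$ be the extension defined by $\Omega$. By (B3), $\Omega$ vanishes on $\mc N\times\mc N$. So the direct product $\mc A=\Z/4(1)\times\mc N$ is an abelian normal subgroup of $\mc E$.

\begin{lemma}\label{lemconj}
An element above $\mathbf x=(a,e,\gamma,g)$ acts on $\mc A$, by conjugation, as
\[(z,n)\mapsto\big(gz-[(a,e),gn],\ gn\big).\]
\end{lemma}

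\begin{proof}
Write $gn=(n_a,n_e)$. We have $\mathbf xn=(gn)\mathbf x$ in $\mc G$. So the term added to $gz$ is
\begin{align*}
\Omega(\mathbf x,n)-\Omega(gn,\mathbf x)&=\pr{e,n_a+n_e}+2B(e,n_e)-\pr{n_e,a+e}-2B(n_e,e)\\
&=\pr{e,n_a}+2\pr{e,n_e}-\pr{a,n_e}.
\end{align*}
Since $n_a\equiv n_e\pmod{2W}$, this equals $-\pr{e,n_a}-\pr{a,n_e}$ modulo $4$.
\end{proof}

\subsection{Summing the obstruction over a cube}\label{sscube}
Suppose first only that the face $\omega_m=0$ lies in $Z(\ba)$. Let $S'$ consist of $\Sigma_0$ and the primes of this face, including $\ell_0$. By Lemma \ref{lemglue}, the lifts $\tilde c_x$ at its vertices form a cochain $c$ with values in $W$. Modulo $2W$ it is a cocycle on $G_{S'}$.

\begin{lemma}\label{lemgamma}
There is a cochain $\gamma:G_{S'}\to\F_2$ that vanishes on the inertia subgroup of $G_q$ for each $q\in S'\setminus\Sigma_0$ and satisfies
\[\gamma(gh)=\gamma(g)+\gamma(h)+B(c(g),gc(h))+\psi(g)Q(c(h)).\]
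\end{lemma}

\begin{proof}
We show that the $2$-cocycle $\theta_c$ is locally trivial. At $v\in\Sigma_0$, the values of $c$ are constant functions modulo $2W$, so $\theta_c=0$. At $q\in S'\setminus\Sigma_0$, the cocycle $c$ factors through the unramified quotient and has inertia invariant values in $W/2W$. Either $\psi$ is unramified at $q$, or these values are fixed by $s_1$, in which case $Q(c)=0$ by (B2). In both cases $\theta_c$ is inflated from $\widehat\Z$, and so it is trivial. Hence $\theta_c=\partial\gamma$ for some $\gamma$. On the inertia group at $q$, the function $\gamma$ is a character, which we remove by adding $\epsilon_q$ if necessary.
\end{proof}

We fix one such $\gamma$ for each face. It does not depend on $\ell$.

\begin{proposition}\label{proprefl}
If the whole cube lies in $Z(\ba)$, then
\[\sum_\omega(-1)^{|\omega|}\lambda(x_\omega)=2\big(\gamma(\sigma_\ell)+\gamma(\sigma_{\ell_0})\big)\quad\text{in }\Z/4.\]
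\end{proposition}

\begin{proof}
By Lemma \ref{lemglue}, the lifts $\tilde c_x$ and $c_{x,v}$ at the vertices form cochains $f$ on $G_S$ and $f_v$ on $G_v$, with values in $W\times W$. Put
\[j(g)=(0;f(g),\gamma(g),g),\qquad j_v(g)=(0;f_v(g),\gamma(g),g).\]
These are maps to $\mc E$ that become homomorphisms modulo $\mc A$. So $j(g)j(h)j(gh)^{-1}$ is a $2$-cocycle $(\phi,\partial f)$ with values in $\mc A$. In the same way $j_v$ gives a cocycle $(\phi_v,\partial f_v)$. By Lemma \ref{lemconj}, the cocycle condition says that
\[\partial\phi=[f\cup\partial f]=\sum_\omega(-1)^{|\omega|}\partial\zeta_{x_\omega}.\]
On $G_v$ the two cocycles differ by the coboundary of a cochain $(z_v,f-f_v)$. Therefore
\[\phi_v+\partial z_v=\phi+[f\cup(f-f_v)]=\phi+\sum_\omega(-1)^{|\omega|}b(\tilde c_{x_\omega}\cup w_{x_\omega,v}).\]
Reciprocity for the cocycle $\phi-\sum(-1)^{|\omega|}\zeta_{x_\omega}$ now gives
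\[\sum_\omega(-1)^{|\omega|}\lambda(x_\omega)=\sum_{v\in S}\inv_v\phi_v.\]
Explicitly, if we view $j_v$ as a map to $\mc G$, then
\[\phi_v(g,h)=\Omega(j_v(g),j_v(h))-\Omega(\partial f_v(g,h),j_v(gh)).\]

If $v\in\Sigma_0$, then $f_v$ is a cocycle with $e=0$, and $\epsilon$ vanishes on $G_v$. So $\phi_v=0$. If $v$ is neither in $\Sigma_0$ nor a prime of the cube, then $\phi_v$ is unramified and has invariant zero.

Let $q$ be a prime of the cube, and write $\sigma=\sigma_q$ and $\tau=\tau_q$. Then $\phi_q$ is inflated from $\Gal(\Q_q^{\rm ur}(\sqrt q)/\Q_q)=\widehat\Z\times\Z/2$. The second cohomology of this group with coefficients in $\Z/4$ has two generators. One is inflated from $\Z/2$ and is represented by a symmetric cocycle. It dies on $G_q$, because $q\equiv1\pmod8$ and so $\Q_q(\sqrt q)$ lies in a cyclic extension of degree $8$. The other is twice the cup product of the unramified quadratic character with $\epsilon_q$, and has invariant $2$. It follows that
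\[\inv_q\phi_q=\phi_q(\tau,\sigma)-\phi_q(\sigma,\tau).\]
We have $j_q(\tau)=(0,0,0,\tau)$, and hence $\phi_q(\sigma,\tau)=0$. Write $f_q(\sigma)=(a,e)$ and $c=a+e$. Then $\partial f_q(\tau,\sigma)=(\tau-1)(a,e)$ is an element $(n_a,n_e)$ of $\mc N$. At most one of $\psi(\tau)$ and $\epsilon(\tau)$ is nonzero, so
\[\inv_q\phi_q=\epsilon(\tau)\big(Q(c)+2\gamma(\sigma)+2B(c,e)\big)+2\psi(\tau)Q(e)-\pr{n_e,c}-2B(n_e,e).\]

\emph{Case 1: $q=p_i^\nu$ with $i<m$.} Here $\epsilon(\tau)=0$. The function $n_e$ equals $-2e$ on the slice $\omega_i=\nu$ and vanishes elsewhere. On this slice $c$ has values in $2^{m-1}\Lambda$, so $\pr{n_e,c}=0$ by (B3). If $i\neq1$, then $\psi(\tau)=0$, and \eqref{eqB} gives $2B(n_e,e)=-B(n_e,n_e)=0$. If $i=1$, then $\psi(\tau)=1$ and $n_e\equiv s_1e+e\pmod{2W}$, so $2B(n_e,e)=2Q(e)$ by (B2). Either way the invariant is zero.

\emph{Case 2: $q=\ell$.} Here $\tau(a,e)=(e,a)$, so $n_e=a-e$ and $c=n_e+2e$. Modulo $4$ we get $Q(c)=2\pr{n_e,e}=\pr{n_e,c}$ and $2B(c,e)=2B(n_e,e)$. The invariant is $2\gamma(\sigma_\ell)$.

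\emph{Case 3: $q=\ell_0$.} Here $\tau(a,e)=(-e,-a)$, so $c=-n_e\in U$. Then $Q(c)=\pr{n_e,c}=0$, and the invariant is $2\gamma(\sigma_{\ell_0})$.
\end{proof}

\section{Equidistribution of the obstruction}\label{secequi}
Section \ref{sscancel} turns Proposition \ref{proprefl} into cancellation on every algebraic set. Section \ref{ssproof} uses this for many values of $m$ to prove Theorem \ref{thmlattice}.

\subsection{Cancellation on algebraic sets}\label{sscancel}
We use the following consequence of the Cauchy--Schwarz inequality \cite{Gow}. Let $\varphi$ be a complex function on a product of $n'$ finite sets. Let $u_1,\dots,u_{n'}$ be functions bounded by $1$, with $u_i$ independent of the $i$th variable. Then
\begin{equation}\label{eqbox}
\big|\Av\varphi\,u_1\cdots u_{n'}\big|^{2^{n'}}\leq\Av_{z^0,z^1}\ \prod_{\omega\in\{0,1\}^{n'}}\mc C^{|\omega|}\varphi(z_1^{\omega_1},\dots,z_{n'}^{\omega_{n'}}),
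\end{equation}
where $\mc C$ is complex conjugation.

Keep the cell and the admissible colour $\ba$. Let $I\supset P$ be the product of the $m$ intervals that contain $P_1,\dots,P_m$. Draw four primes from each of these intervals, and let $\vartheta(d_0)$ be the probability that their product with $d_0$ is not good.

\begin{proposition}\label{propcancel}
Suppose that $D$ is large enough in terms of $m$ and the orthogonal lattice. There is a negligible $\nu$, independent of the cell and the colour, such that for every algebraic set $Z\subset Z(\ba)$,
\[\Big|\sum_{x\in Z}\sqrt{-1}^{\,\lambda(x)}\Big|\ll(\nu+\vartheta(d_0))^{4^{-m}}|I|.\]
\end{proposition}

\begin{proof}
Apply \eqref{eqbox} to $1_Z\sqrt{-1}^{\,\lambda}$ on $I$. Write a cube as $\mathbf C\times\{\ell_0,\ell\}$, where $\mathbf C$ has dimension $m-1$. Cubes with a repeated prime make a negligible contribution. Define
\[\kappa(\mathbf C,\ell_0,\ell)=(-1)^{\gamma(\sigma_\ell)+\gamma(\sigma_{\ell_0})}\]
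if $\mathbf C$ has no repeated prime, $\mathbf C\times\{\ell_0\}\subset Z$ and $\ell\in P_m$. Here $\gamma$ is the cochain of that face. Put $\kappa=0$ otherwise. By Proposition \ref{proprefl}, it is enough to bound
\begin{equation}\label{eqkappa}
\Av_{\ell_0,\ell}\ \Av_{\mathbf C}\ \kappa(\mathbf C,\ell_0,\ell)\prod_{x\in\mathbf C}1_Z(x,\ell).
\end{equation}

\emph{Step 1. Removing the indicator functions.} Let $\mc F$ be the finite group of functions modulo $2^m$ generated by equations for $Z$. If $(x,\ell_0)\in Z$ and $\ell\in P_m$, then
\[1_Z(x,\ell)=\Av_{f\in\mc F}\exp\Big(2\pi\sqrt{-1}\,\frac{f(x,\ell)-f(x,\ell_0)}{2^m}\Big).\]
In the expression of $f$ as an element of $R$, a term with $m\notin T$ cancels in this difference, and the term with $T=\{1,\dots,m\}$ is zero modulo $2^m$. Every other term is independent of one of $x_1,\dots,x_{m-1}$. We may therefore fix $\ell_0$, $\ell$ and one $f$ for each vertex of $\mathbf C$, and apply \eqref{eqbox} to $\kappa$, taking the $m-1$ \emph{pairs} $(p_i^0,p_i^1)$ as the variables. With Jensen's inequality, the $2^{m-1}$th power of the absolute value of \eqref{eqkappa} is at most
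\begin{equation}\label{eqkappa2}
\Av\ \prod_{\omega\in\{0,1\}^{m-1}}\kappa(\mathbf C_\omega,\ell_0,\ell).
\end{equation}
Here we draw two pairs of primes from each of the first $m-1$ intervals, and $\mathbf C_\omega$ uses pair number $\omega_i$ in the $i$th interval.

\emph{Step 2. The sum over $\ell$.} Fix all the primes other than $\ell$. At the cost of $\vartheta(d_0)$ and a negligible amount, we may assume that they are distinct and that their product with $d_0$ is good. We may also assume that each $\mathbf C_\omega\times\{\ell_0\}$ lies in $Z$. Let $W_\omega$, $c_\omega$ and $\gamma_\omega$ be the objects attached to this face, and put $\gamma^*=\sum_\omega\gamma_\omega$.

By quadratic reciprocity, $\ell$ lies in $P_m$ exactly when $\sigma_\ell$ fixes $K(\bar c)$ and $\chi_q(\sigma_\ell)=\chi_q(\sigma_{\ell_0})$ for all odd primes $q\in\Sigma_0$. Expand the second condition in characters. We must then bound the mean over $\ell$ of $\varphi_u(\sigma_\ell)$, where $u$ is a product of such primes and
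\[\varphi_u(g)=1_{G_{K(\bar c)}}(g)\,\chi_u(g)\,(-1)^{\gamma^*(g)}.\]
This function factors through a Galois field whose degree is bounded in terms of $m$ and the lattice, and which is unramified outside $\Sigma_0$ and the fixed primes. That field is equidistributed. So it suffices to find $z\in G$ with $\varphi_u(zg)=-\varphi_u(g)$ for all $g$.

Let $H$ be the subgroup of $G$ that fixes $K$ and the square roots of the fixed primes. It is normal and acts trivially on each $W_\omega/2W_\omega$. On $H$, each $c_\omega\bmod2W_\omega$ is an equivariant homomorphism, and Lemma \ref{lemgamma} gives
\[\gamma_\omega(ghg^{-1}h^{-1})=\pr{c_\omega(g),c_\omega(h)}\bmod2\qquad(g,h\in H).\]
Since $\bar c$ is unramified at the fixed primes, \eqref{eqonto} implies $\bar c(H)=M$. Choose $g,h_0\in H$ with $b(\bar c(g),\bar c(h_0))=1$ in $\F_2$. Let $\tau_i$ be the inertia generator at a prime of pair number $0$ in the $i$th interval. Define $h_i=\tau_ih_{i-1}\tau_i^{-1}h_{i-1}^{-1}$ and $h=h_{m-1}$. Then
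\[c_\omega(h)=\prod_i(\tau_i-1)\,c_\omega(h_0)\quad\text{in }W_\omega/2W_\omega.\]
If $\omega\neq0$, then some $\tau_i$ acts trivially on $W_\omega$, so this is zero. If $\omega=0$, it is $\prod_i(1+s_i)c_0(h_0)$, all of whose coefficients equal $\bar c(h_0)$. The coefficients of $c_0(g)$ sum to $\bar c(g)$. So the commutator $z=ghg^{-1}h^{-1}$ has
\[\gamma^*(z)=b(\bar c(g),\bar c(h_0))=1.\]
It fixes $K(\bar c)$ and all quadratic fields, and it is killed by each $c_\omega$ modulo $2$. So it has the required property. Thus \eqref{eqkappa2} is at most $\vartheta(d_0)$ plus a negligible amount, and the proposition follows.
\end{proof}

\subsection{Proof of the theorem on orthogonal lattices}\label{ssproof}
For $(d,\bar c)\in\mc S$ and $j\geq3$, let $f_j(d,\bar c)$ be the number of distinct reductions modulo $8$ of the $j$-Selmer cocycles that lift $\bar c$. This is nonincreasing in $j$.

\begin{proposition}\label{propdrop}
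Fix $m\geq4$ and an integer $n_0\geq1$, and let $D$ be as in Proposition \ref{propcancel}. Counting pairs in $\mc S$, we have
\[\#\{f_m>0,\ f_3\leq n_0\}\leq2\,\#\{f_{m+2}<\min(n_0,f_{m-1})\}+o(|\mc B|).\]
\end{proposition}

\begin{proof}
By Proposition \ref{propmoment}(b), we need only consider pairs that lie in cells. Fix a cell. Let $A(x)$ be the group of colours realized at $x$. Let $f^*(x)$ be the number of distinct cocycles $c_x\bmod8$ that come from admissible colours in $A(x)$. Such a cocycle determines, and is determined by, the elements $a_j$ and $2v_i$ modulo $8$. So $f^*(x)$ depends only on $A(x)$.

An $m$-Selmer cocycle lifting $\bar c$ takes an even value at each $\tau_{x_i}$, so it realizes an admissible colour. With the remark after \eqref{eqsmall}, this gives
\[f_m\leq f^*\leq f_{m-1},\]
and these inequalities come from inclusions of the sets being counted.

Let $A$ be a group of colours for which $0<f^*\leq n_0$. Choose an admissible $\ba\in A$, and form the function $\lambda$ on $Z(\ba)$. For each group $A'\supset A$, the set $\{x:A(x)\supset A'\}$ is algebraic by Lemma \ref{lemglue}, so Proposition \ref{propcancel} applies to it. The group of all colours has order $\exp(O(\LL))$, and hence has $\exp(O(\LL^3))$ chains of subgroups. M\"obius inversion gives
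\[\Big|\sum_{A(x)=A}\sqrt{-1}^{\,\lambda(x)}\Big|\leq\exp(O(\LL^3))\,(\nu+\vartheta(d_0))^{4^{-m}}|I|.\]
Taking real parts, we see that up to this error $\lambda(x)\neq0$ for at least half of the $x$ with $A(x)=A$. At such a point Lemma \ref{lemvanish} gives $f_{m+2}<f^*\leq\min(n_0,f_{m-1})$. Every pair in the cell with $f_m>0$ and $f_3\leq n_0$ belongs to such a group $A$.

It remains to add up the errors. There are $\exp(O(\LL^2))$ groups $A$ in each cell, $\exp(O(\LL))$ cells for each $d_0$, and at most $n^m$ choices of the $m$ intervals. For each choice of intervals, the mean of $\vartheta(d_0)$ over $d_0$ is negligible by Lemma \ref{lembox}(2). By Jensen's inequality, the total error is a negligible multiple of $|\mc B|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmlattice}]
Fix integers $u,J\geq1$, and put $n_0=(2^ru)^2$. Choose $D$ large enough for all $m\leq3J+1$. Sum Proposition \ref{propdrop} over $m=4,7,\dots,3J+1$. The sequence $f_3\geq f_6\geq\cdots$ can drop to a value below $n_0$ at most $n_0$ times. So Proposition \ref{propmoment}(a) gives
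\[J\cdot\#\{f_{3J+3}>0,\ f_3\leq n_0\}\leq(2n_0C+o(1))|\mc B|.\]
By Proposition \ref{propmoment}(a) and (c), outside a proportion $C/u+o(1)$ of $\mc B$, the full $1$-Selmer cocycles are all spread and number at most $u$. Each of them then has $f_3\leq n_0$, by Lemma \ref{lemtight}. So the proportion of $d\in\mc B$ that have a full $(3J+3)$-Selmer cocycle is at most
\[C/u+2n_0C/J+o(1).\]
Sum over the boxes of Lemma \ref{lembox} and let $X\to\infty$. Since $C$ does not depend on $u$ or $J$, we may then let $J\to\infty$, and finally $u\to\infty$.
\end{proof}

\section{Heights}\label{secheights}
Section \ref{ssheights} recalls the height pairing and relates it to an orthogonal representation. Section \ref{sslattice} studies the lattices generated by cocycles in that representation. The main theorems are proved in Section \ref{ssmain}.

\subsection{Heights and first order deformations}\label{ssheights}
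Let $E/\Q_2$ be a finite extension, with ring of integers $\mc O$ and uniformizer $\varpi$. Let $V$ now be any representation of $G$ over $E$ that is unramified outside a finite set $\Sigma\supset\{2,\infty\}$, is de Rham at $2$, and has a perfect alternating equivariant pairing $\pr{\ ,\ }:V\times V\to E(1)$.

\begin{assumption}\label{assV}
\begin{enumerate}[label=(\arabic*)]
\item The image of $G$ spans $\End_E(V)$ over $\Q_2$.
\item $H^0(G_v,V\otimes\chi)=0$ for all finite $v\in\Sigma$ and all $\chi:G_v\to\{\pm1\}$.
\end{enumerate}
\end{assumption}

By local duality and the Euler characteristic formula, $H^2(G_v,V^d)=0$ for all $v\in\Sigma_d$, and $H^1(G_v,V^d)=0$ if also $v\neq2$. The space $H^1(G_2,V^d)$ has dimension $\dim V$ and carries a perfect symmetric pairing. The subspace $H^1_f(G_2,V^d)$ is its own annihilator \cite[Proposition 3.8]{BK}. By Poitou--Tate duality, so is
\[\mc I_d=\loc_2H^1(G_{\Sigma_d},V^d),\]
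and $H^2(G_{\Sigma_d},V^d)$ is dual to the kernel of $\loc_2$ on $H^1(G_{\Sigma_d},V^d)$. Here and below, $G_2$ is the decomposition group at $2$.

Let $\eta=\log\circ\chi_{\rm cyc}:G\to\Z_2$. For a finite place $v\in\Sigma_d$, let $Z_{f,v}$ be the space of cocycles $G_v\to V^d$ with class in $H^1_f$. A \emph{splitting} at $v$ is a linear map $s_v$ from $Z_{f,v}$ to $1$-cochains such that
\[\partial s_v(z)=-\eta\cup z,\qquad s_v(\partial w)=\eta\cup w\quad(w\in V).\]
Splittings exist because $H^0$ and $H^2$ vanish. For $v\neq2$ there is only one. At $2$ we fix one for each of the eight possible restrictions of $\chi_d$. At $\infty$ we let $Z_{f,\infty}$ consist of all cocycles and put $s_\infty=0$.

Let $c,c'$ be cocycles with classes in $H^1_f(\Q,V^d)$. The class of $\pr{c\cup c'}$ is locally trivial, so $\pr{c\cup c'}=\partial\gamma$ on $G_{\Sigma_d}$. The \emph{cyclotomic height} is
\[h(c,c')=\sum_{v\in\Sigma_d}\inv_v\big(\eta\cup\gamma-\pr{s_v(c)\cup c'}\big).\]
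It depends only on the two classes.

Up to normalization, this is the construction of \cite{Nek1}. The term at $v$ is a local height of the mixed extension $(c,c',\gamma)$: it is bilinear, and it changes by $\inv_v(\eta\cup\xi)$ when a cocycle $\xi$ is added to $\gamma$. Any two such local heights differ by a bilinear form on $H^1_f(G_v,V^d)$. On the other hand, we may add to $s_2$ any linear map from $H^1_f(G_2,V^d)$ to cocycles, and by local duality this produces every bilinear form. So our definition includes the heights attached to splittings of the Hodge filtration and to ordinary filtrations.

Suppose that $c^\sharp$ is a cochain on $G_{\Sigma_d}$ with $\partial c^\sharp=-\eta\cup c$. Then $\eta\cup\gamma-\pr{c^\sharp\cup c}$ is a global cocycle, and reciprocity gives
\begin{equation}\label{eqheight}
h(c,c)=\inv_2\pr{(c^\sharp-s_2(c))\cup c}.
\end{equation}

For $t\in E$, let $V_t$ be the space $V\oplus V$ with the action and pairing
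\begin{gather*}
g(w_1,w_2)=(gw_1,\ gw_2+t\eta(g)gw_1),\\
b_E((w_1,w_2),(w_1',w_2'))=\pr{w_2,w_1'}-\pr{w_1,w_2'}.
\end{gather*}
This pairing is symmetric and equivariant. A pair $(c,c^\sharp)$ is a cocycle in $V_1^d$ exactly when $c$ is a cocycle and $\partial c^\sharp=-\eta\cup c$. The space of local cocycles
\begin{equation}\label{eqZt}
\mc Z_{v,t}=\{(z,\ ts_v(z)+z'):z,z'\in Z_{f,v}\}
\end{equation}
contains the coboundaries of $V_t^d$.

\begin{lemma}\label{lemsymm}
The splittings at $2$ can be changed, without changing any value $h(c,c)$, so that all the $\mc Z_{v,t}$ are isotropic for $b_E$.
\end{lemma}

\begin{proof}
Only $v=2$ matters. The cup product of two elements with first components $z,z_1$ has invariant $tA(z,z_1)$, where
\[A(z,z_1)=\inv_2\big(\pr{s_2(z)\cup z_1}-\pr{z\cup s_2(z_1)}\big).\]
This is a form on $H^1_f(G_2,V^d)$, and it is alternating because $b_E$ is symmetric. Add to $s_2$ a linear map $\xi$ from $H^1_f$ to cocycles with $\inv_2\pr{\xi(z)\cup z_1}=-\frac12A(z,z_1)$. This makes $A$ zero, and changes $h(c,c)$ by $\frac12A(c,c)=0$.
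\end{proof}

\subsection{Construction of a lattice}\label{sslattice}
Fix a $G$-stable $\mc O$-lattice $T_0\subset V$. Discarding finitely many $d$, we assume that $d$ has a prime factor outside $\Sigma$. Let $H_d$ be the subgroup of $G$ that acts trivially on $V$ and on $\sqrt d$. It lies in the kernel of $\eta$. For $u,u'\in E^\times$ and $u''\in E$, the map
\begin{equation}\label{eqtri}
(w_1,w_2)\mapsto(uw_1,\ u'w_2+u''w_1)
\end{equation}
is an isomorphism from $V_t$ to $V_{tu'/u}$, and it takes $\mc Z_{v,t}$ to $\mc Z_{v,tu'/u}$.

\begin{lemma}\label{lemlattice}
There is an integer $a\geq0$ with the following property. Let $\mathbf c=(c_1,c_2)$ be a cocycle on $G$ with values in $V_t^d$. Suppose either that $t=0$ and the classes of $c_1,c_2$ are linearly independent, or that $t=1$ and the class of $c_1$ is nonzero. Then after a transformation \eqref{eqtri}, the group $\Lambda=\mathbf c(H_d)$ is a $G$-stable lattice with
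\begin{equation}\label{eqsandwich}
2^a(T_0\oplus T_0)\subset\Lambda\subset T_0\oplus T_0.
\end{equation}
In the second case the new value of $t$ is $\varpi^j$ for some $j\geq0$.
\end{lemma}

\begin{proof}
Let $\mathsf n(w_1,w_2)=(0,w_1)$. We claim that the $\Q_2$-span of $G$ in $\End(V_1)$ is $\End_E(V)[\mathsf n]$. It surjects onto $\End_E(V)$, and the kernel is $\mathsf n$ times a two-sided ideal. If the kernel were zero, then $V_1$ would be semisimple over $\Q_2[G]$. There would then be a $\Q_2$-linear endomorphism $\xi$ of $V$ with $\eta(g)=\xi-g\xi g^{-1}$ for all $g$. Taking traces gives $\eta=0$, which is false. This proves the claim.

So for some $a$, the image of $\Z_2[G]$ in $\End(V_t)$ contains $2^a\mc M$, where $\mc M=\End_{\mc O}(T_0)$ for $t=0$ and $\mc M=\End_{\mc O}(T_0)[\mathsf n]$ for $t=1$.

On $H_d$ the cocycle $\mathbf c$ is a continuous equivariant homomorphism. So $\Lambda$ is a finitely generated $G$-stable $\Z_2$-module, and $2^a\mc M\Lambda\subset\Lambda\subset\mc M\Lambda$. By Morita equivalence, $\mc M\Lambda=T_0\otimes\mathfrak j$ for a finitely generated $\mc O$-module $\mathfrak j\subset E^2$, which is stable under $\mathsf n$ if $t=1$.

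Inertia at a prime factor of $d$ outside $\Sigma$ gives a central element of $G/H_d$ that acts on $V^d$ by $-1$. So $H^1(G/H_d,V^d)=0$, and restriction to $H_d$ is injective on $H^1(G,V^d)$. It follows that $\mathfrak j$ has rank two in both cases. A transformation \eqref{eqtri} takes it to $\mc O^2$. If $t=1$, stability under $\mathsf n$ forces $u'/u\in\mc O$, and we adjust $u'$ by a unit.
\end{proof}

There are only finitely many $\Z_2$-lattices satisfying \eqref{eqsandwich}. For each of them, compose $b_E$ with a $\Q_2$-linear map $E\to\Q_2$ chosen so that the resulting pairing $b$ is integral on $\Lambda$ and nonzero modulo $2$. Suppose that $\Lambda$ is stable in $V_t$, and that we are given local conditions at $\Sigma$ that are isotropic for $b_E$. Then we obtain an orthogonal lattice, which we denote by $\Lambda_t$. If the cocycle in Lemma \ref{lemlattice} is unramified outside $\Sigma_d$ and satisfies the local conditions, then its reductions are full $m$-Selmer cocycles of $\Lambda_t$ for all $m$, because $H_d\subset G_{K(\sqrt d)}$.

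\subsection{The symmetric cube Selmer group}\label{ssmain}
For each $\chi:G_2\to\{\pm1\}$, fix a proper subspace $L_\chi$ of $H^1_f(G_2,V\otimes\chi)$ and a splitting.

\begin{theorem}\label{thmmain}
Let $V$ satisfy Assumption \ref{assV}. For all $d$ outside a set of density zero, every nonzero $c\in H^1_f(\Q,V^d)$ satisfies:
\begin{enumerate}[label=(\alph*)]
\item $H^1_f(\Q,V^d)=Ec$;
\item $\loc_2c\notin L_{\chi_d}$;
\item $h(c,c)\neq0$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1. Proof of (a).} Two independent Selmer classes give a cocycle in $V_0^d$ that satisfies the isotropic conditions $\mc Z_{v,0}$. By Lemma \ref{lemlattice}, one of finitely many orthogonal lattices then has full $m$-Selmer cocycles for $d$, for all $m$. By Theorem \ref{thmlattice}, such $d$ have density zero.

\emph{Step 2. Proof of (b).} Write $L=L_{\chi_d}$, so that $L\subset L^\perp$. Suppose that $\loc_2c\in L$. Since $\mc I_d$ is its own annihilator,
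\[\dim(\mc I_d\cap L^\perp)-\dim(\mc I_d\cap L)=\tfrac12\dim V-\dim L>0.\]
So there is a class $c_2\in H^1(G_{\Sigma_d},V^d)$ with $\loc_2c_2\in L^\perp\setminus L$. It is independent of $c$. The subspace $L\oplus L^\perp$ of $H^1(G_2,V_0^d)$ is isotropic for $b_E$ and stable under \eqref{eqtri}. Use it as the local condition at $2$, and argue with $(c,c_2)$ as in Step 1.

\emph{Step 3. Lifting a class of height zero.} By Lemma \ref{lemsymm}, we may assume that the $\mc Z_{v,t}$ are isotropic. Let $d$ satisfy (a) and (b), and suppose that $h(c,c)=0$. By (b), the map $\loc_2$ is injective on $H^1(G_{\Sigma_d},V^d)$. So $H^2(G_{\Sigma_d},V^d)=0$, and there is a cochain $c^\sharp$ with $\partial c^\sharp=-\eta\cup c$. By \eqref{eqheight} and (a), the class of $c^\sharp-s_2(c)$ on $G_2$ lies in
\[(\mc I_d\cap H^1_f)^\perp=\mc I_d+H^1_f.\]
After subtracting a global cocycle from $c^\sharp$, the cocycle $(c,c^\sharp)$ lies in $\mc Z_{2,1}$ at $2$. It lies in $\mc Z_{v,1}$ at the other $v\in\Sigma$, because $H^1(G_v,V^d)=0$.

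Lemma \ref{lemlattice} now gives a lattice $\Lambda$ satisfying \eqref{eqsandwich}, a value $t=\varpi^j$, and a cocycle $\mathbf c:G_{\Sigma_d}\to\Lambda_t^d$ that satisfies the conditions $\mc Z_{v,t}$ and maps $H_d$ onto $\Lambda$. For each fixed $j$, such $d$ have density zero by Theorem \ref{thmlattice}.

\emph{Step 4. Large values of $j$.} Fix $m\geq3$. We claim that if $j$ is large enough in terms of $m$, then $\mathbf c\bmod2^m$ is a full $m$-Selmer cocycle of $\Lambda_0$, with the conditions $\mc Z_{v,0}$.

Indeed, for large $j$, \eqref{eqsandwich} shows that $\Lambda$ is stable in $V_0$ and that the two actions agree on $\Lambda/2^{m+1}$. At $q\in\Sigma_d\setminus\Sigma$, the cocycle has the form \eqref{eqlocal}. The same $w$ then gives a cocycle for $\Lambda_0$ that is congruent to it modulo $2^m$. At $v\in\Sigma$, write $\mathbf c=(z,ts_v(z)+z')$ as in \eqref{eqZt}. The cocycle $z$ has values in $T_0$, so it lies in a fixed compact set. Hence $ts_v(z)$ has values in $2^{m+a}T_0$ for large $j$. Then $(z,z')$ is an admissible cocycle for $\Lambda_0$ that is congruent to $\mathbf c$ modulo $2^m$. This proves the claim.

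So the upper density of the set of $d$ where (c) fails is at most that of the set of $d$ for which one of the finitely many $\Lambda_0$ has a full $m$-Selmer cocycle. This tends to zero as $m\to\infty$, by Theorem \ref{thmlattice}.
\end{proof}

The theorem remains true if the $L_\chi$ and the splittings are only defined over a finite extension $E'$ of $E$. To see this, intersect $L_\chi$ with the $E$-rational classes, and compose $s_2$ with an $E$-linear retraction $E'\to E$. For an $E$-rational class $c$, the new height $h(c,c)$ is the image of the old one under the retraction.

Now let $E$ be the field generated over $\Q_2$ by the traces of $\rho_F$. Since $\rho_F$ is odd, it is defined over $E$. Put $\rho=\rho_F(\frac{2-k}{2})$, which has determinant $\chi_{\rm cyc}$.

\begin{lemma}\label{lemsym}
For odd $n\geq1$, the representation $V=\Sym^n(\rho)(\frac{1-n}{2})$ satisfies Assumption \ref{assV}. For $n=1$ this also holds when $F$ has complex multiplication.
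\end{lemma}

\begin{proof}
By the Ramanujan conjecture and local-global compatibility \cite{Car,Sai}, the Weil--Deligne representations of $\rho$ are pure of weight $-1$ at all primes, including $2$. The same then holds for $V\otimes\chi$. This gives (2).

The image of $\rho$ is Zariski dense in $GL_2$ \cite{Rib}, so $V$ is absolutely irreducible. Let $A$ be the $\Q_2$-span of $G$ in $\End_E(V)$. Its $E$-span is $\End_E(V)$. So $A$ has no nonzero nilpotent ideal, and its center is a subfield $E_0$ of $E$. Hence $A$ is central simple over $E_0$, we have $A\otimes_{E_0}E=\End_E(V)$, and the traces of $V$ lie in $E_0$. For $n=1$ this proves $E_0=E$, using only absolute irreducibility.

In general, let $\iota\in\Gal(\overline\Q_2/E_0)$. Then $V^\iota\cong V$. The representation $\Sym^n\otimes\det^{(1-n)/2}$ of $GL_2$ is faithful. By Zariski density, the isomorphism normalizes its image and so induces an automorphism of $GL_2$. This automorphism fixes the scalars, so it is inner. Thus $\rho^\iota\cong\rho$, and $\iota$ fixes $E$. So $E_0=E$, which gives (1).
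\end{proof}

\begin{proof}[Proof of Theorems \ref{thmA}, \ref{thmB} and \ref{thmC}]
Theorem \ref{thmA} follows from Theorem \ref{thmmain} and Lemma \ref{lemsym} with $n=3$.

Let $N$ be odd. A noncritical refinement is a Frobenius stable line in $D_{\rm crys}(\rho_F)$, over a finite extension $E'$, that differs from the Hodge line. One exists by weak admissibility. It induces a flag in the $(\varphi,\Gamma)$-module $\mathbf D$ of $V$ over $E'$. The middle step $\mathbf D^+$ of this flag is Lagrangian, and $\mathrm{Fil}^0D_{\rm dR}(\mathbf D^+)=0$. Put $\mathbf D^-=\mathbf D/\mathbf D^+$. By purity and local duality, $H^0$ and $H^2$ of $\mathbf D^\pm\otimes\chi_d$ vanish. The Euler characteristic formula and the dimension formula for $H^1_f$ then give
\[H^1(\mathbf D^+\otimes\chi_d)=H^1_f(G_2,V^d).\]

Let $\mc R_0$ be the local ring, at the trivial character, of the disc of characters of the cyclotomic $\Z_2$-extension. It is a discrete valuation ring with uniformizer $T$, and $G$ acts on it by the universal character. At this point of the disc, the Selmer complex is the mapping fiber of
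\[R\Gamma(G_{\Sigma_d},V^d\otimes\mc R_0)\to R\Gamma(\mathbf D^-\otimes\chi_d\otimes\mc R_0),\]
since the local complexes at the other primes of $\Sigma_d$ are acyclic. It is perfect and commutes with base change \cite{Pot,KPX}. By definition, $\ord_{T=0}\mc L_d$ is the length of its $H^2$.

Modulo $T$, the complex has cohomology only in degrees $1$ and $2$, namely $H^1_f(\Q,V^d)$ and its dual. Let $d$ satisfy the conclusions of Theorem \ref{thmmain}, for splittings that we specify below. If the Selmer group is zero, the complex is acyclic. Otherwise it is represented by multiplication by some $f\in T\mc R_0$ on $\mc R_0$, and $T^2\mid f$ exactly when the generator $c$ lifts to $H^1$ of the complex modulo $T^2$.

Now $V\otimes\mc R_0/T^2\cong V_1$. The image of $H^1(\mathbf D^+\otimes\chi_d\otimes\mc R_0/T^2)$ in $H^1(G_2,V_1^d)$ is an extension of $H^1_f$ by $H^1_f$. So it is given by $\mc Z_{2,1}$ for some splitting, which depends only on the restriction of $\chi_d$ to $G_2$. These are the splittings that we use. If $c$ lifted, then \eqref{eqheight} would give $h(c,c)=0$, contrary to Theorem \ref{thmmain}(c). So $f$ has order one, and Theorem \ref{thmB} follows.

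Finally, Theorem \ref{thmC} follows by applying Theorems \ref{thmA} and \ref{thmB} to the nonzero class that the main theorem of \cite{Mun} provides for $F\otimes\chi_d$.
\end{proof}

\end{document}
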